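\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\pf}{\medskip\noindent\underline{Proof}\ }

\begin{document}
\title{OPERATORS FROM SUBSPACES TO QUOTIENTS\\ OF A WEAK HILBERT SPACE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a real or complex weak Hilbert space $X$ such that every operator from a subspace of $X$ to a quotient of $X$ is a multiple of the canonical map plus a compact operator. The space has an equivalent uniformly convex norm, and the distance of its $n$-dimensional subspaces to $\ell_2^n$ can be made to grow arbitrarily slowly.
\end{abstract}

\section{Introduction}

The scalar field $\F$ is $\mathbb R$ or $\mathbb C$. Subspaces are closed and operators are bounded. If $Y$ and $Z$ are subspaces of $X$, then $I_{Y,Z}:Y\to X/Z$ is the restriction of the quotient map. For $F$ of dimension $n$, $d(F)$ is the Banach--Mazur distance from $F$ to $\ell_2^n$. A space is a {\em weak Hilbert space} \cite{P2} if there are $c,D>0$ such that every finite dimensional subspace $H$ contains a subspace $F$ with $\dim F\geq c\dim H$ and $d(F)\leq D$, which is the range of a projection of norm at most $D$ on the whole space.

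Extending a result of Gowers and Maurey \cite{GM}, Ferenczi \cite{F1} proved that an operator from a subspace of a complex hereditarily indecomposable (H.I.) space into that space is a strictly singular perturbation of a multiple of the inclusion. Gowers \cite{G} showed that the perturbation need not be compact, so compactness can only be expected in particular spaces. Argyros and Haydon \cite{AH} obtained it for operators defined on the whole of a non-reflexive space. Recently Wang and Zhu \cite{WZ} obtained it for all operators from subspaces of a real reflexive space into that space; their complex result concerns operators on the whole complexification.

We allow the range to be any quotient, over either field, and we do this in a space which is locally as close to Hilbert space as possible.

\paragraph{Theorem}
{\em Let $(\omega_n)$ be a sequence of numbers greater than $1$ which tends to infinity. There is an infinite dimensional Banach space $X$ over $\F$, with a bimonotone basis, such that:

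(i) for all subspaces $Y$ and $Z$ of $X$, every operator from $Y$ to $X/Z$ equals $\lambda I_{Y,Z}+S$ for some scalar $\lambda$ and some compact operator $S$;

(ii) $X$ is a weak Hilbert space and has an equivalent uniformly convex norm;

(iii) $d(F)\leq\omega_n$ for every $n$-dimensional subspace $F$ of $X$.}

\medskip
The case $Z=\{0\}$ of (i) is Ferenczi's conclusion with a compact remainder. The condition $\omega_n\to\infty$ cannot be dropped, since a space in which $d(F)$ is bounded is isomorphic to a Hilbert space.

Ferenczi constructed a uniformly convex H.I. space \cite{F2}, and a space whose infinite dimensional subspaces of quotients are all H.I. \cite{F3}. To our knowledge, no superreflexive space was known on which every operator is scalar plus compact. The theorem also answers Casazza's question whether a weak Hilbert space can be H.I. This question is recorded by Argyros, Beanland and Raikoftsalis \cite{ABR}, who built a weak Hilbert space whose operators are diagonal plus strictly singular.

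Several ingredients come from earlier work. As in \cite{WZ}, the norm is an $\ell_2$-sum of recursively defined seminorms. The coding is that of \cite{MR} and \cite{GM}. The restrictions on the supports of our functionals are inspired by saturation under constraints \cite{OS,AM}. Interpolation was used to control the geometry of an H.I. space in \cite{F2}; we use a discrete form of the real method. The passage from nearly Euclidean tails to the weak Hilbert property follows Johnson \cite{Jo}.

The main difference from these constructions is that all our special functionals carry the same weight, and that the seminorms satisfy a Bessel inequality. This keeps $X$ close to Hilbert space. One use of the coding then gains only a constant factor, but it does so on $X$ and $X^*$ simultaneously, and it can be repeated.

By the next lemma, assertion (i) reduces to a property of weakly null sequences.

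\section{A reduction}

We say that $X$ has {\em property $(*)$} if, whenever $(y_n)\subset X$ and $(g_n)\subset X^*$ are weakly null and $g_n(y_n)\to0$,
\[
\inf\Big\{\Big\|\sum a_ny_n\Big\|\,\Big\|\sum a_ng_n\Big\| :\ (a_n)\text{ finitely supported},\ a_n\geq0,\ \sum a_n^2=1\Big\}=0 .
\]

\paragraph{Lemma 1}
{\em A reflexive space with property $(*)$ satisfies (i).}

\pf Let $T:Y\to X/Z$ and identify $(X/Z)^*$ with $Z^\perp$. In this proof $(y_n)$, $(u_n)$ are weakly null sequences in $Y$, and $(g_n)$, $(h_n)$ are weakly null sequences in $Z^\perp$.

First, $g_n(y_n)\to0$ implies $g_n(Ty_n)\to0$. Otherwise we can pass to a subsequence and find $c\neq0$ with $|g_n(Ty_n)-c|<|c|/4$ for all $n$ and $\sum_{n\neq k}|g_n(Ty_k)|<|c|/4$. Then $|(\sum a_ng_n)(T\sum a_ny_n)|\geq|c|/2$ for all $(a_n)$ as in $(*)$, which is impossible.

Next we find $\lambda$ such that $S=T-\lambda I_{Y,Z}$ always satisfies $g_n(Sy_n)\to0$. If $g_n(y_n)\to0$ for all choices of sequences, take $\lambda=0$. If not, choose $(u_n)$, $(h_n)$ and $\lambda$ with $h_n(u_n)\to1$ and $h_n(Tu_n)\to\lambda$. Suppose that $g_n(y_n)\to c$ and $g_n(Ty_n)\to c'$. Replacing $(u_n,h_n)$ by a fast subsequence, we may assume that $g_n(u_n)$, $h_n(y_n)$, $g_n(Tu_n)$ and $h_n(Ty_n)$ tend to $0$. Then $(g_n-ch_n)(y_n+u_n)\to0$, so $c'=\lambda c$ by the first step. Passing to subsequences gives the claim in general.

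If $S$ were not compact, reflexivity would give a weakly null $(y_n)$ and norm one functionals $f_n\in Z^\perp$ with $\inf|f_n(Sy_n)|>0$. We may assume that $f_n\to f$ weakly, and then $g_n=f_n-f$ contradicts the second step.

\section{A norm on $c_{00}$}

\paragraph{Definition 1}
Let $V$ be the space of finitely supported scalar arrays indexed by $\{(l,n)\in\N^2: 1\leq l\leq n\}$. We call $l$ the {\em row} and $n$ the {\em column}. Thus $v=(v_l)$, where $v_l$ belongs to $V_l={\rm span}\{e_n:n\geq l\}\subset c_{00}$. A second copy $V'$ of $V$ acts on $V$ by the usual bilinear pairing. The {\em rows} and {\em columns of an array} are those which meet its support. We use three kinds of coordinate projections on $V$ and $V'$.

\begin{itemize}
\item For $I\subset\N$, $Q_I$ keeps the rows in $I$. We write $Q_{>m}$ for $Q_{(m,\infty)}$.
\item For an interval $E$, $P_E$ keeps the columns in $E$. It also acts on $c_{00}$.
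\item For a finite set $A\subset\N$, $\Pi_A$ keeps the entries $(l,n)$ such that $[l,n]$ meets $A$. We write $\Pi_p$ for $\Pi_{\{p\}}$; it keeps the entries with $l\leq p\leq n$.
\end{itemize}

Define $J:c_{00}\to V$ by $(Jx)_l=P_{[l,\infty)}x$. It commutes with each $P_E$, and its transpose is $J^*f=\sum_lf_l$.

We shall define a norm $N_l$ on each $V_l$, and put $N_l(x)=N_l((Jx)_l)$ for $x\in c_{00}$. We then set
\[
\norm v^2=\sum_lN_l(v_l)^2,\qquad \norm x=\norm{Jx},\qquad \norm x_I=\norm{Q_IJx},\qquad \norm x_{>m}=\norm{Q_{>m}Jx}.
\]
The space $V'$ has the dual norm, which is the $\ell_2$-sum of the dual norms of the rows.

\paragraph{Definition 2}
Put
\[
K=2000,\quad C=25K,\quad \theta_m=\frac{2^{-m}}{2K},\quad \delta=\min\Big(\frac43,\ \inf_n\omega_n\Big),\quad q_m=\delta^{-2^{1-m}}.
\]
Then $\delta>1$, $\delta^2<2$ and $\prod_{m\geq1}q_m^{-1/2}=\delta$.

Let $\gamma_0=s_0=1$. Choose $t_0,\gamma_1,s_1,t_1,\gamma_2,\dots$ in this order, with $s_m,t_m\in\N$ and $0<\gamma_m\leq\gamma_{m-1}$, subject to the following conditions. For $m\geq1$, writing $\alpha_m=\gamma_m/s_{m-1}$ and $\e_m=\theta_m\alpha_m$,
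\begin{gather}
(1-q_m)\sum_{k\geq0}q_m^k\min(1,t_{m-1}^{2k}\gamma_m^2)\leq\theta_m^2,\label{gamma}\\
s_m\geq s_{m-1}+1+2\e_m^{-2}+mt_{m-1},\qquad t_m\geq(s_m/\gamma_m)^2.\label{growth}
\end{gather}
For $m\geq0$,
\begin{equation}\label{slow}
t_m>5^{8m+4},\qquad \omega_n\geq2(3K)^{m+1}\ \text{ whenever }n^2+1>t_m .
\end{equation}
Condition (\ref{gamma}) holds for small $\gamma_m$ by dominated convergence. Note that $m\leq t_{m-1}\leq s_m\leq t_m$ and $t_m^{-1/2}\leq\alpha_m\leq\gamma_m$.

Call an array {\em rational} if its entries have rational real and imaginary parts. Fix an injection $\sigma$ into $\N$, defined on all tuples $(m,r,\varphi_1,\dots,\varphi_i)$ with $m,r\in\N$, $i\geq0$ and rational $\varphi_1,\dots,\varphi_i\in V'$. We require $\sigma(m,r,\varphi_1,\dots,\varphi_i)$ to exceed $m$, $r$, all columns of $\varphi_1,\dots,\varphi_i$ and, if $i\geq1$, $\sigma(m,r,\varphi_1,\dots,\varphi_{i-1})$. Let $\Lambda_m$ be the set of values of $\sigma$ at tuples beginning with $m$. These sets are disjoint, and $\Lambda_m\subset(m,\infty)$.

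\paragraph{Definition 3}
The norm $N_m$ is defined from the norms $N_l$, $l>m$, by means of two sets of functionals.

Let $W_m$ be the set of $f\in V'$ such that
\[
f=Q_{>m}f,\qquad\norm f\leq1,\qquad\norm{\Pi_pf}\leq\alpha_m\ \text{ for all }p,
\]
and $f=\Pi_Af$ for some $A$ with $|A|\leq s_{m+1}$.

A sequence $(\varphi_1,\dots,\varphi_k)$, $k\leq t_m$, of rational functionals of norm at most $1$ is {\em $m$-special} if there is $r$ such that each $\varphi_i$ is supported in the single row $j_i=\sigma(m,r,\varphi_1,\dots,\varphi_{i-1})$. Let $\cS_m$ be the set of functionals
\[
t_m^{-1/2}P_E(\varphi_1+\dots+\varphi_k),
\]
where $(\varphi_i)$ is $m$-special and $E$ is an interval.

For $W=W_m$ or $W=\cS_m$, put $|v|_W=\sup_{f\in W}|f(v)|$ and define the seminorm $[\,\cdot\,]_W$ by
\begin{equation}\label{smooth}
[v]_W^2=(1-q_m)\sum_{k\geq0}q_m^k\inf_{w\in V}\Big(\norm{Q_{>m}(v-w)}^2+t_{m-1}^{2k}|w|_W^2\Big).
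\end{equation}
Write $\tau_m(v)=[v]_{W_m}$ and $\psi_m(v)=[v]_{\cS_m}$. Finally set
\[
M_m(v)^2=25\,\tau_m(v)^2+K^2\psi_m(v)^2,\qquad N_m(x)^2=|x(m)|^2+M_m(Jx)^2 .
\]

We check that this recursion makes sense. Fix $\nu$ and use only arrays with columns at most $\nu$. There are then $\nu$ rows, and the formulas define $N_\nu,N_{\nu-1},\dots,N_1$ in turn. Each $N_m$ is a norm on the corresponding part of $V_m$. Indeed $[v]_W\geq|v|_W/\sqrt2$, and $W_m$ contains a nonzero multiple of every coordinate functional in a row $l>m$. By downward induction, every $P_E$ preserves $W_m$ and $\cS_m$ and is contractive for $N_m$.

The same induction shows that the norms for $\nu+1$ extend those for $\nu$. In fact $P_{[1,\nu]}$ maps the sets $W_m$, $\cS_m$ for $\nu+1$ onto those for $\nu$: in a special sequence, truncate the first term having a column beyond $\nu$ and discard the later terms, which lie in rows beyond $\nu$. Moreover, when $v=P_{[1,\nu]}v$, we may replace $w$ by $P_{[1,\nu]}w$ in (\ref{smooth}).

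So all the norms are defined and satisfy the formulas above. Let $X$ be the completion of $(c_{00},\norm\cdot)$. Then $(e_n)$ is a bimonotone basis of $X$.

\paragraph{Remark 1}
In row $l$, $\Pi_A$ acts as $P_{[a,\infty)}$ with $a=\min(A\cap[l,\infty))$, or as $0$ if there is no such $a$. Hence $\Pi_A$, $1-\Pi_A$ and $\Pi_B-\Pi_A$, for $A\subset B$, act in each row as interval projections. They are therefore contractive on $V$ and $V'$. Grouping the rows according to the value of $a$ gives $\norm{\Pi_Aw}\leq\sum_{p\in A}\norm{\Pi_pw}$. In particular
\begin{equation}\label{few}
|v|_{W_m}\leq s_{m+1}\max_p\norm{\Pi_pv}.
\end{equation}

In an $m$-special sequence, every entry $(l,n)$ of $\varphi_i$ satisfies $l=j_i$ and, unless $\varphi_i$ is the last term, $n<j_{i+1}$. So each $\Pi_p$ annihilates all the terms but at most one. Since $t_m^{-1/2}\leq\alpha_m$ and $t_m\leq s_{m+1}$, we get $\cS_m\subset W_m$. Thus $\psi_m\leq\tau_m$ and $M_m\leq2K\tau_m$.

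\section{Lemmas}

\paragraph{Lemma 2}
{\em Let $W=W_m$ or $W=\cS_m$, and let $v\in V$.

(a) $|v|_W/\sqrt2\leq[v]_W\leq\norm{Q_{>m}v}$, and $\psi_m(v)\leq\norm{Q_{\Lambda_m}v}$.

(b) If $\norm v\leq a$ and $|v|_W\leq\gamma_ma$, then $[v]_W\leq\theta_ma$. When $W=W_m$, it follows that $M_m(v)\leq2^{-m}a$.

(c) If $v=\Pi_pv$ for some $p$, then $M_m(v)\leq2^{-m}\norm v$.

(d) Let $c>0$ and $f\in cW_m$. There is $\hat f\in V'$, supported in row $m$ and in the columns of $f$, with $J^*\hat f=J^*f$ and $\norm{\hat f}\leq\sqrt2\,c/5$. If $f\in c\,\cS_m$, then $\norm{\hat f}\leq\sqrt2\,c/K$.}

\pf The lower bound in (a) follows from $|v|_W\leq\norm{Q_{>m}(v-w)}+|w|_W$. For the upper bounds take $w=0$ and $w=v-Q_{\Lambda_m}v$ in (\ref{smooth}). For (b), take the better of $w=0$ and $w=v$ in each term and use (\ref{gamma}). In (c), every $f\in W_m$ satisfies $|f(v)|=|(\Pi_pf)(v)|\leq\gamma_m\norm v$, so (b) applies.

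For (d), let $\hat f$ have $J^*f$ as its row $m$. For $x\in V_m$,
\[
|(J^*f)(x)|=|f(Jx)|\leq\sqrt2\,c\,\tau_m(Jx)\leq\sqrt2\,c\,N_m(x)/5 .
\]
If $f\in c\,\cS_m$, use $\psi_m$ in place of $\tau_m$.

\paragraph{Lemma 3}
{\em Let $\cA=(a_{ih}P_{E_{ih}})_{i,h\leq t}$, where $|a_{ih}|\leq1$ and the $E_{ih}$ are intervals. Suppose that, for every $n$, the scalar matrix $(a_{ih}1_{E_{ih}}(n))$ is a contraction of $\ell_2^t$. If $t\leq t_{m-1}$, then $\cA$ has norm at most $\delta$ on $\ell_2^t(V_m,N_m)$.}

\pf Restrict to columns at most $\nu$. We prove the bound $\delta_m=\prod_{l\geq m}q_l^{-1/2}$ by downward induction on $m$. Let $\mathbf v$ and $\mathbf w$ be $t$-tuples in $V$, with seminorms extended to tuples by $\ell_2$-sums. By the induction hypothesis, and since $P_E$ preserves $W$,
\[
\norm{Q_{>m}\cA(\mathbf v-\mathbf w)}\leq\delta_{m+1}\norm{Q_{>m}(\mathbf v-\mathbf w)},\qquad|\cA\mathbf w|_W\leq t_{m-1}|\mathbf w|_W .
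\]
So the $k$-th infimum in (\ref{smooth}) for $\cA\mathbf v$ is at most $\delta_{m+1}^2$ times the $(k+1)$-th infimum for $\mathbf v$. Summing over $k$ gives
\[
[\cA\mathbf v]_W^2\leq\delta_{m+1}^2q_m^{-1}[\mathbf v]_W^2=\delta_m^2[\mathbf v]_W^2 .
\]
Finally $\cA$ commutes with $J$, and it is contractive on the $m$-th coordinates.

\paragraph{Consequences}
If $t\leq t_{l-1}$, every scalar contraction of order $t$ has norm at most $\delta$ on $\ell_2^t(V_l)$. Next let $E_1,\dots,E_t$ be disjoint intervals, with $t\leq t_{l-1}$. Taking matrices with one nonzero column or one nonzero row, we get
\begin{equation}\label{ell2}
\sum_iN_l(P_{E_i}y)^2\leq2N_l(y)^2,\qquad N_l\Big(\sum_iP_{E_i}y_i\Big)^2\leq2\sum_iN_l(y_i)^2 .
\end{equation}
By transposition, the dual norm of $N_l$ also satisfies (\ref{ell2}).

\paragraph{Lemma 4}
{\em Let $w\in V$ or $w\in V'$, with $\norm w\leq1$. There are sets $\emptyset=A_0\subset A_1\subset\cdots$ with $[1,k]\subset A_k$, $|A_k|\leq s_k$ and
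\[
\norm{\Pi_p(1-\Pi_{A_k})w}\leq\e_k\qquad(p,k\geq1).
\]
The arrays $w^{[k]}=(\Pi_{A_{k+1}}-\Pi_{A_k})w$, $k\geq0$, vanish for large $k$ and add up to $w$. Moreover, for every set $I$ of indices,}
\[
\sum_k\norm{w^{[k]}}^2\leq2,\qquad\Big\|\sum_{k\in I}w^{[k]}\Big\|^2\leq2\sum_{k\in I}\norm{w^{[k]}}^2 .
\]

\pf Given $A_{k-1}$, start with $A=A_{k-1}\cup\{k\}$. As long as some $p$ satisfies $\norm{\Pi_p(1-\Pi_A)w}>\e_k$, add $p$ to $A$. The arrays $\Pi_p(1-\Pi_A)w=(\Pi_{A\cup\{p\}}-\Pi_A)w$ met in this process vanish in the rows $l\leq k$. In each row $l>k$ they are restrictions of $w_l$ to disjoint intervals. By (\ref{ell2}), if $t\leq t_k$ steps can be made, then $t\e_k^2<2$. Since $t_k\geq2\e_k^{-2}$, the process stops after fewer than $2\e_k^{-2}$ steps. The resulting set $A_k$ has at most $s_k$ elements, by (\ref{growth}).

In row $l$, only $w^{[0]},\dots,w^{[l-1]}$ can be nonzero, and they are restrictions of $w_l$ to disjoint intervals. As $l\leq t_{l-1}$, the remaining assertions follow from (\ref{ell2}).

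\paragraph{Lemma 5}
{\em For every $v\in V$, $\big(\sum_m\tau_m(v)^2\big)^{1/2}\leq5\norm v$.}

\pf Assume $\norm v=1$, apply Lemma 4, and write
\[
v=\Pi_{A_{m-1}}v+\big(v^{[m-1]}+v^{[m]}+v^{[m+1]}\big)+(1-\Pi_{A_{m+2}})v .
\]
The first and last terms have norm at most $1$. For $f\in W_m$, Remark 1 gives $\norm{\Pi_{A_{m-1}}f}\leq s_{m-1}\alpha_m=\gamma_m$, so $|\Pi_{A_{m-1}}v|_{W_m}\leq\gamma_m$. By (\ref{few}),
\[
|(1-\Pi_{A_{m+2}})v|_{W_m}\leq s_{m+1}\e_{m+2}\leq\gamma_{m+2}\leq\gamma_m .
\]
Lemma 2 now yields
\[
\tau_m(v)\leq2\theta_m+\norm{v^{[m-1]}}+\norm{v^{[m]}}+\norm{v^{[m+1]}} .
\]
The $\ell_2$-norm in $m$ of the right hand side is at most $1/K+3\sqrt2<5$.

\section{$X$ is a weak Hilbert space}

\paragraph{Proposition 1}
{\em Let $x\in c_{00}$ be supported in $(L,\infty)$. Then
\begin{equation}\label{low}
N_m(x)\leq M_m(Q_{>L}Jx)+2^{-m}\norm x\qquad(m\leq L),
\end{equation}
and $\norm x\leq C\norm x_{>L}$.}

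\pf We have $Jx=\Pi_LJx+Q_{>L}Jx$, and $x(m)=0$ for $m\leq L$. So (\ref{low}) follows from Lemma 2(c). By Lemma 5 and the inequality $M_m\leq2K\tau_m$,
\[
\norm x\leq\norm x_{[1,L]}+\norm x_{>L}\leq(10K+1)\norm x_{>L}+\norm x/\sqrt3 .
\]
Hence $\norm x\leq25K\norm x_{>L}$.

\paragraph{Proposition 2}
{\em The space $X$ satisfies (ii) and (iii). In particular it is reflexive.}

\pf We use the following criterion of Lindenstrauss and Pe{\l}czy\'nski (see \cite[Chapter 2]{P1}). A finite dimensional space $F$ has $d(F)\leq D$ provided that $\sum\norm{y_i}^2\leq D^2\sum\norm{x_h}^2$ for all finite families in $F$ such that
\[
\sum|f(y_i)|^2\leq\sum|f(x_h)|^2\qquad(f\in F^*).
\]
This last relation means that $(y_i)$ is the image of $(x_h)$ under a scalar contraction.

If $\dim F=n$, the pairs consisting of the form $f\mapsto|f(x)|^2$ and the number $\norm x^2$, for $x\in F$, lie in a real space of dimension at most $n^2+1$. By Carath\'eodory's theorem for cones, it is enough to consider families of $n^2+1$ vectors. Thus $d(F)\leq D$ if all scalar contractions of order $n^2+1$ have norm at most $D$ on $\ell_2^{n^2+1}(F)$.

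{\em Euclidean distances.} Let $F\subset X$ have dimension $n$. If $n^2+1\leq t_0$, Lemma 3 gives $d(F)\leq\delta\leq\omega_n$. Otherwise choose $L\geq1$ with $t_{L-1}<n^2+1\leq t_L$, and consider on $c_{00}$ the norm
\[
|x|_L^2=\sum_{l\leq L}|x(l)|^2+\norm x_{>L}^2 .
\]
Since $\norm x_{>m-1}^2\leq|x(m)|^2+(1+4K^2)\norm x_{>m}^2$, we have $|x|_L\leq\norm x\leq(3K)^L|x|_L$. For $|\cdot|_L$, scalar contractions of order at most $t_L$ have norm at most $\delta$. By density and (\ref{slow}), $d(F)\leq2(3K)^L\leq\omega_n$.

{\em Uniform convexity.} Lemma 3, applied to an orthogonal matrix of order $2$, gives
\[
\norm{x+y}^2+\norm{x-y}^2\leq2\delta^2(\norm x^2+\norm y^2).
\]
As $\delta^2<2$, the space $X$ is uniformly non-square. Such a space is superreflexive \cite{Ja}, and so it has an equivalent uniformly convex norm \cite{E}.

{\em The weak Hilbert property.} Let $X_L$ be the closed span of $\{e_k:k>L\}$. By Lemma 3 and Proposition 1, scalar contractions of order at most $t_L$ have norm at most $2C$ on tuples in $X_L$. By transposition the same holds in $X_L^*$.

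Let $H\subset X$ have dimension $n$. Put $L=\lfloor n/2\rfloor$ and $F=H\cap X_L$, so that $\dim F\geq n/2$. Using a $\frac12$-net in the sphere of $F$, choose at most $5^{2n}$ norm one functionals on $X_L$ which norm $F$ up to a factor $2$. Their span $G$ has dimension at most $5^{4L+2}$. By (\ref{slow}), $d(G^*)=d(G)\leq2C$.

The natural map $R:X_L\to G^*$ is a contraction, and $\norm{Rx}\geq\norm x/2$ on $F$. Hence $d(F)\leq4C$. There is a projection $P$ of $G^*$ onto $RF$ with $\norm P\leq2C$. Then $(R_{|F})^{-1}PRP_{(L,\infty)}$ projects $X$ onto $F$ with norm at most $4C$.

\section{Pairs of block sequences}

We say that a sequence in $V'$ {\em escapes} if each fixed row is a row of only finitely many of its terms.

\paragraph{Definition 4}
Let $a,b>0$. Sequences $(x_n)\subset c_{00}$ and $(f_n)\subset V'$ form an {\em $(a,b)$-pair} if there are an integer $L$ and finite intervals $L<E_1<E_2<\cdots$ such that:

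\begin{itemize}
\item $E_n$ contains the support of $x_n$ and the columns of $f_n$;
\item $\norm{x_n}_{>L}\leq a$ and $\norm{f_n}\leq b$ for all $n$;
\item $(f_n)$ escapes, and $f_n(Jx_n)\to0$.
\end{itemize}

By Proposition 1, we then have $\norm{x_n}\leq Ca$ and $\norm{J^*f_n}_{X^*}\leq b$. A pair $(\tilde x_k,\tilde f_k)$ is a {\em blocking} of $(x_n,f_n)$ if there are finite sets $G_1<G_2<\cdots$ and numbers $a_n\geq0$ with
\[
\sum_{n\in G_k}a_n^2=1,\qquad\tilde x_k=\sum_{n\in G_k}a_nx_n,\qquad J^*\tilde f_k=\sum_{n\in G_k}a_nJ^*f_n .
\]
A blocking of a blocking is a blocking.

Only $J^*\tilde f_k$ is prescribed in this definition, so we are free to move a functional to other rows. The next lemma is a first use of this freedom.

\paragraph{Lemma 6}
{\em Let $(f_n)$ be an escaping sequence in the unit ball of $V'$, and let $\e>0$. After passing to a subsequence, there are an integer $k$ and escaping sequences $(f'_n)$, $(f''_n)$, supported in the columns of $f_n$, such that
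\[
J^*f_n=J^*(f'_n+f''_n),\qquad\norm{f'_n}\leq2,\qquad\norm{f''_n}\leq\e,
\]
and $f'_n=\Pi_{B_n}f'_n$ for some $B_n$ with $|B_n|\leq k$.}

\pf Put $\eta=\e/4$ and apply Lemma 4 to each $f_n$. Pass to a subsequence along which $\norm{f_n^{[i]}}$ converges for every $i$. The limits are square summable. So, after discarding finitely many terms, there are $i_0\geq1$ and integers $i_n\geq i_0$ tending to infinity such that
\[
\sum_{i_0\leq i<i_n}\norm{f_n^{[i]}}^2\leq\eta^2/2 .
\]
Split $f_n$ into three parts. The first part, $\sum_{i<i_0}f_n^{[i]}$, has norm at most $1$ and is fixed by some $\Pi_A$ with $|A|\leq s_{i_0}$. The second part, $\sum_{i_0\leq i<i_n}f_n^{[i]}$, has norm at most $\eta$.

The third part consists of the terms with $i\geq i_n$. Each of these is supported in rows beyond $i$, is fixed by some $\Pi_A$ with $|A|\leq s_{i+1}$, and satisfies $\norm{\Pi_pf_n^{[i]}}\leq\theta_i\alpha_i$ for all $p$. Hence
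\[
f_n^{[i]}\in\max(\norm{f_n^{[i]}},\theta_i)\,W_i .
\]
Move each of these terms to row $i$ by Lemma 2(d), and let $g_n$ be the sum of the results. Then $(g_n)$ escapes, $J^*g_n$ is the image of the third part under $J^*$, and
\[
\norm{g_n}^2\leq\frac2{25}\Big(2+\sum_i\theta_i^2\Big)\leq\frac14 .
\]

Apply the same procedure to $(2g_n)$, and continue for $\nu$ steps in all, where $2^{-\nu}\leq\e/2$. Let $f'_n$ be the sum of the first parts, with their factors $1,\frac12,\frac14,\dots$ Let $f''_n$ be the corresponding sum of the second parts, plus the last remainder. Then $\norm{f'_n}\leq2$ and $\norm{f''_n}\leq2\eta+2^{-\nu}\leq\e$. For $B_n$ take the union of the $\nu$ sets $A$ attached to the first parts.

\section{Blocking a pair}

In this section we fix a $(1,1)$-pair $(x_n,f_n)$, with $L$ and $E_n$ as in Definition 4. Passing to a subsequence, we assume that the limits
\[
\rho_l=\lim_nN_l(x_n),\qquad\pi_l=\lim_n\norm{x_n}_{\Lambda_l}
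\]
exist for all $l$. Both sequences are square summable, because $\norm{x_n}\leq C$ and the $\Lambda_l$ are disjoint. Increasing $L$ and discarding finitely many terms, we also assume that
\begin{equation}\label{L}
\sum_{l>L}\pi_l^2<K^{-2},\qquad2^{-L}C\leq\frac1{2K}.
\end{equation}
For $j>L$, let $\Gamma_j=\bigcup_{L<l\leq j}\Lambda_l$. This is a subset of $(L,\infty)$.

\paragraph{Lemma 7}
{\em Let $j>L$. Every infinite set of indices contains a set $F$ of $t_j$ elements such that $u=t_j^{-1/2}\sum_{n\in F}x_n$ is supported in $(j,\infty)$ and}
\[
\norm u_{>L}\leq8,\qquad\norm u_{\Gamma_j\setminus\{j\}}\leq2/K .
\]

\pf Let $\eta=2^{-j}/(2Kt_j^{1/2})$, and choose $R_0>j$ with $\sum_{l>R_0}\rho_l^2<\eta^2$. Select $n_1<\dots<n_{t_j}$ in the given set so that, with $R_i=\max E_{n_i}$,
\[
E_{n_i}>R_{i-1},\qquad\norm{x_{n_i}}_{(R_0,R_{i-1}]}\leq\eta,\qquad\norm{x_{n_i}}_{\Gamma_j}\leq1/K .
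\]
At each step these conditions hold for all large indices. Let $F=\{n_1,\dots,n_{t_j}\}$.

In the rows $l>j$, (\ref{ell2}) applies to $t_j$ vectors. Hence
\[
\norm u_{>j}^2\leq2,\qquad\norm u_{\Gamma_j\cap(j,\infty)}^2\leq2/K^2 ,
\]
and $\norm u\leq\sqrt2\,C$ by Proposition 1.

In row $j$, since $\Lambda_j\subset\Gamma_j\cap(j,\infty)$, Lemma 2(a) gives
\[
N_j(u)^2\leq25\norm u_{>j}^2+K^2\norm u_{\Lambda_j}^2\leq52 .
\]

For the rows $l<j$, write $Ju=\Pi_{R_0}Ju+w+v$, where
\[
w=t_j^{-1/2}\sum_iQ_{(R_0,R_{i-1}]}Jx_{n_i},\qquad v=t_j^{-1/2}\sum_iQ_{>R_{i-1}}Jx_{n_i}.
\]
We have $M_l(\Pi_{R_0}Ju)\leq2^{-l}\sqrt2\,C$ by Lemma 2(c), and $M_l(w)\leq2Kt_j^{1/2}\eta\leq2^{-l}$. The $i$-th term of $v$ has norm at most $t_j^{-1/2}$, and its rows and columns lie in $(R_{i-1},R_i]$. So $\norm v\leq1$ and $\norm{\Pi_pv}\leq t_j^{-1/2}$ for all $p$. By (\ref{few}) and (\ref{growth}),
\[
|v|_{W_l}\leq s_jt_j^{-1/2}\leq\gamma_j\leq\gamma_l ,
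\]
so $M_l(v)\leq2^{-l}$ by Lemma 2(b). Altogether $N_l(u)\leq2^{-l}\cdot2C$, and (\ref{L}) gives $\norm u_{(L,j)}\leq1/K$.

Therefore $\norm u_{>L}^2\leq K^{-2}+52+2$ and $\norm u_{\Gamma_j\setminus\{j\}}^2\leq3/K^2$.

\paragraph{Proposition 3}
{\em Every $(1,1)$-pair has a blocking which is a $(400,2/K)$-pair.}

\pf Fix $m>L$. We construct one term $(x,f)$ of the blocking, using indices as large as we please, such that the rows of $f$ are at least $m$.

\medskip
{\em Choice of the coefficients.} Apply Lemma 6 with $\e=\gamma_m/(CK)$. Keep only a subsequence on which $|f_n(Jx_n)|\leq\e$, and on which the rows of $f'_n$ and $f''_n$ exceed $m$ and exceed $\max E_{n'}$ for all earlier indices $n'$ of the subsequence. Then the $f'_n$ have disjoint rows, and so do the $f''_n$. Each $\Pi_p$ annihilates all the $f'_n$ but at most one. Also
\[
|f'_n(Jx_n)|\leq|f_n(Jx_n)|+|f''_n(Jx_n)|\leq\e+C\e\leq\gamma_m .
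\]

Let $k$ be the integer given by Lemma 6. We build an $m$-special sequence $(\varphi_i)_{i\leq t_m}$ with $r=k$. Suppose $\varphi_1,\dots,\varphi_{i-1}$ have been chosen, and let
\[
j=j_i=\sigma(m,k,\varphi_1,\dots,\varphi_{i-1})>\max(m,k).
\]
Use Lemma 7 to choose a set $F_i$ of $t_j$ indices in our subsequence. Take it after the previous sets, and so far out that the rows of $f'_n$ exceed $j$ for $n\in F_i$. Put
\[
u_i=t_j^{-1/2}\sum_{n\in F_i}x_n,\qquad g_i=t_j^{-1/2}\sum_{n\in F_i}f'_n .
\]
Then $\norm{g_i}\leq2$ and $\norm{\Pi_pg_i}\leq2t_j^{-1/2}\leq2\alpha_j$ for all $p$. Moreover $g_i$ is fixed by some $\Pi_A$ with $|A|\leq kt_j\leq s_{j+1}$. Thus $g_i\in2W_j$, and Lemma 2(d) gives $\hat g_i$ in row $j$ with $\norm{\hat g_i}\leq2\sqrt2/5$.

Choose a rational $\varphi_i$, supported in the support of $\hat g_i$, with $\norm{\varphi_i-\hat g_i}\leq\e$. Then $\norm{\varphi_i}\leq1$. Since
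\[
\hat g_i(Ju_i)=g_i(Ju_i)=t_j^{-1}\sum_{n\in F_i}f'_n(Jx_n)
\]
and $N_j(u_i)\leq8$, we have
\begin{equation}\label{orth}
|\varphi_i(Ju_i)|\leq\gamma_m+8\e\leq2\gamma_m .
\end{equation}
When the construction is complete, put $a_n=(t_mt_{j_i})^{-1/2}$ for $n\in F_i$. Then $\sum a_n^2=1$. Let
\[
x=\sum a_nx_n=t_m^{-1/2}\sum_iu_i .
\]

{\em The functional.} The functional $\varphi=t_m^{-1/2}\sum_i\varphi_i$ belongs to $\cS_m$. Lemma 2(d) gives $\hat\varphi$ in row $m$ with $\norm{\hat\varphi}\leq\sqrt2/K$. Put
\[
f=\hat\varphi+t_m^{-1/2}\sum_i(\hat g_i-\varphi_i)+\sum a_nf''_n .
\]
Then $J^*f=\sum a_nJ^*f_n$. The rows of $f$ are at least $m$, and its columns lie in the intervals $E_n$ that were used. In each of the two sums the terms have disjoint rows, so
\[
\norm f\leq\sqrt2/K+2\e\leq2/K .
\]

{\em The vector.} The vector $x$ is supported in $(m,\infty)$. Let $v=Q_{>m}Jx$. In the rows $l>m$, (\ref{ell2}) applies to the $t_m$ vectors $u_i$. So $\norm v\leq8\sqrt2\leq12$, and $\norm x\leq12C$ by Proposition 1. Let
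\[
z=t_m^{-1/2}\sum_iQ_{\{j_i\}}Ju_i,\qquad\text{so that}\qquad v-z=t_m^{-1/2}\sum_iQ_{(m,\infty)\setminus\{j_i\}}Ju_i .
\]
The rows $j_i$ are distinct, so $\norm z\leq8$. Since $\Gamma_m\subset\Gamma_{j_i}$, Lemma 7 and (\ref{ell2}) give
\begin{equation}\label{off}
\norm{Q_{\Gamma_m}(v-z)}\leq2\sqrt2/K\leq3/K .
\end{equation}

We claim that $|z|_{\cS_m}\leq8\gamma_m$. Consider a functional $\varphi'=t_m^{-1/2}P_E\sum_h\varphi'_h$ in $\cS_m$, whose terms lie in rows $j'_h$. As $\sigma$ is injective, $j'_h=j_i$ implies that $h=i$ and that $\varphi'_{i'}=\varphi_{i'}$ for all $i'<i$. Hence
\[
\varphi'(z)=t_m^{-1}\sum_{i:\ j'_i=j_i}\varphi'_i(JP_Eu_i),
\]
and $\varphi'_i=\varphi_i$ in every term except possibly the last. For all but at most two values of $i$, $P_Eu_i$ is $0$ or $u_i$. Each of the at most three exceptional terms is bounded by $8$, and (\ref{orth}) applies to the others. So $|\varphi'(z)|\leq24/t_m+2\gamma_m\leq8\gamma_m$, as claimed.

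By Lemma 2(b), $\psi_m(z)\leq8\theta_m\leq1/K$. For $l\neq m$ we have $\psi_l(z)=0$, because the rows of $z$ lie in $\Lambda_m$. The sets $\Lambda_l$ being disjoint, Lemma 2(a) and (\ref{off}) give
\[
\Big(\sum_{L<l\leq m}\psi_l(v)^2\Big)^{1/2}\leq\norm{Q_{\Gamma_m}(v-z)}+\psi_m(z)\leq4/K .
\]
Together with Lemma 5, this yields
\[
\Big(\sum_{L<l\leq m}M_l(v)^2\Big)^{1/2}\leq5\cdot5\cdot12+4=304 .
\]
Now apply (\ref{low}) with $m$ in place of $L$, and use (\ref{L}):
\[
\norm x_{>L}\leq\norm x_{(L,m]}+\norm v\leq304+2^{-L}\cdot12C+12\leq400 .
\]

Carry out this construction for $m=L+1,L+2,\dots$, each time with indices beyond those already used. The functionals obtained escape, and $f(Jx)=\sum a_n^2f_n(Jx_n)$ tends to $0$. They form with the vectors the required blocking.

\section{Conclusion}

We verify $(*)$. Let $(y_n)\subset X$ and $(g_n)\subset X^*$ be weakly null, with $g_n(y_n)\to0$. Since $X$ is reflexive, the coordinate functionals form a basis of $X^*$. After passing to a subsequence, we find $x_n$ and $x_n^*$ supported in successive finite intervals $E_n\subset(n,\infty)$ such that
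\begin{equation}\label{pert}
\sum_n\big(\norm{y_n-x_n}+\norm{g_n-x_n^*}\big)<\infty .
\end{equation}
By Proposition 1, $|x_n^*(x)|\leq C\norm{x_n^*}\,\norm{Q_{>n}Jx}$ for $x$ supported in $E_n$. The Hahn--Banach theorem gives $f_n\in V'$, with rows beyond $n$ and columns in $E_n$, such that $J^*f_n=x_n^*$ and $\norm{f_n}\leq C\norm{x_n^*}$. So $(x_n,f_n)$ is an $(a,b)$-pair for some $a$ and $b$.

Apply Proposition 3 $\nu$ times, rescaling at each step. We obtain a blocking $(\tilde x_k,\tilde f_k)$ which is a $(400^\nu a,(2/K)^\nu b)$-pair. Since $800/K<1/2$,
\[
\norm{\tilde x_k}\,\norm{J^*\tilde f_k}\leq2^{-\nu}Cab\qquad\text{for all }k .
\]
By (\ref{pert}), the corresponding combinations of the $y_n$ and of the $g_n$ differ from $\tilde x_k$ and $J^*\tilde f_k$ by terms which tend to $0$ as $k\to\infty$. The infimum in $(*)$ is therefore at most $2^{-\nu}Cab$ for every $\nu$. So $X$ has property $(*)$, and the theorem follows from Lemma 1 and Proposition 2.

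\paragraph{Consequences}
Taking adjoints shows that $X^*$ also satisfies (i).

Let $Z\subset Y\subset X$, with $Y/Z$ infinite dimensional. Composing with the quotient map $Y\to Y/Z$, we see from (i) that every operator from $Y/Z$ to $X/Z$ is a multiple of the inclusion plus a compact operator. Thus, on every infinite dimensional subspace of a quotient of $X$ or of $X^*$, all operators are scalar plus compact.

A projection with infinite dimensional range and kernel is not of this form, so all these spaces are H.I. In particular $X$ is a weak Hilbert space with no unconditional basic sequence, and it does not embed in any space with an unconditional basis. This answers both of the problems stated in Section 2 of the preprint version of \cite{ABR}.

\end{document}
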